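\documentclass[11pt,journal,onecolumn]{IEEEtran}
\usepackage[cmex10]{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Sum Capacity of a Class of Symmetric $K$-User Gaussian Interference Channels with Strong Interference}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, the symmetric Gaussian interference channel with $K\geq 3$ users, cross gain $a$ and power $P$ is studied under strong interference, where its sum capacity has been known only to within a constant gap. An achievable rate is derived from a common linear code in which some coordinates are never transmitted. For $a^2\geq 40K$ and $P\geq 1$, the sum capacity per user is shown to be at most $\frac14\log(a^2P+\frac{1+P}{K-1})$. The converse rests on a lower bound for the entropy of a noisy sum of independent codewords, valid for arbitrary codes and block lengths. The inner and outer bounds coincide whenever a complex number determined by $(a,P,K)$ lies outside the Ford discs, which gives the exact sum capacity on an open set of channels where interference is strong but not very strong. For almost every gain with $a^2\geq 40K$, including every algebraic irrational one, the gap between the bounds tends to zero as $P\to\infty$. For $P\geq 40K$ and $a\neq0$, all users can attain their interference-free capacities if and only if $a^2\geq (1+P)(1+P-\frac{1}{K-1})/P$. Finally, when the sign of the direct links alternates in time, the sum capacity is determined exactly for all $a^2\geq 40K$ and $P\geq1$.
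\end{abstract}

\section{Introduction}
The Gaussian interference channel (GIC) is the basic model for links that share a medium. With two users, its capacity region is known whenever interference is strong \cite{Carleial,Sato,Han}, because each receiver can then decode both messages. With more users this argument breaks down. A receiver is hurt only by the sum of the interfering codewords, and structured codes can make the sum much easier to decode than its terms. The extension of strong interference to three or more users is listed as an open problem in \cite[Ch.~6]{EGK}.

The standard test case is the symmetric $K$-user GIC, in which all cross gains equal $a$. Its sum capacity is known when interference is weak enough to be treated as noise (see, e.g., \cite{AV}), in the degenerate case $a=1$, and when $a^2\geq (1+P)^2/P$, where lattice codes remove interference at no cost \cite{Sridharan}. Its degrees of freedom depend on the arithmetic nature of $a$ \cite{EO,Motahari,WSV}, and its generalized degrees of freedom were found in \cite{JV}. At finite power, Ordentlich, Erez and Nazer \cite{OEN} determined the sum capacity under strong interference to within $c/2$ plus a few bits per user, outside an outage set containing a fraction $2^{-c}$ of the gains. Chaaban and Sezgin \cite{Chaaban} extended the approximation to the capacity region and gave a scheme with no outage set. Further outer bounds appear in \cite{Nam}. To our knowledge, the exact sum capacity was not known on any open set of parameters where interference is strong and reduces capacity, and neither was the threshold at which it stops doing so.

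Our converse resembles that of Liu and Erkip \cite{LE} for the Gaussian broadcast interference channel, which combines two steps. First, an interferer of rate $R$ that arrives over a strong link raises the entropy of interference plus noise by at least $R$. Second, a non-Gaussian codeword inside an output entropy is replaced by Gaussian noise, at a price of half a bit \cite{ZE}. For the $K$-user GIC, the first step alone gives the two-user bound $\frac14\log(1+P+a^2P)$. Both steps have counterparts here. We show that $K-1$ interferers raise the entropy by $R+\frac12\log(K-1)$, however well they are aligned, up to terms that measure how far their noisy codewords are from Gaussian. We also replace the half bit by a term of the same kind. These terms cancel when the bounds of the $K$ receivers are added.

On the achievability side, all users share one linear code, and each receiver searches jointly for its own codeword and the sum of the others. This meets the outer bound unless $a$ is too close to a rational number. To handle such gains, we add code coordinates that are never transmitted. If the offending rational is $p/q$, each added coordinate costs $\frac14\log(K-1)$ and recovers $\log|p|$. The two bounds together yield the exact sum capacity on an explicit set, the exact very strong interference threshold, and a vanishing gap for almost all large gains. Our converse requires $a^2\geq 40K$, and the constant $40$ has not been optimized.

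Section II describes the channel. The inner bound is derived in Section III and the outer bound in Section IV. Capacity results follow in Section V, and Section VI lists what remains open.

\emph{Notation}: We write $\mathcal{C}(x)=\frac12\log(1+x)$ and $m=K-1$. Logarithms are natural, except in the numerical results. The letter $Z$, with or without decorations, denotes independent standard Gaussian noise of the appropriate size. We use $\one$ for the all-ones vector, $e_j$ for the $j$th unit vector, $\preceq$ for the positive semidefinite order, $D(\cdot\|\cdot)$ for relative entropy and $W_2$ for the quadratic Wasserstein distance. A quadratic form is identified with its symmetric matrix.

\section{Channel Model}
The symmetric GIC with $K\geq3$ users is given by
\begin{align}
Y_k=X_k+a\sum_{j\neq k}X_j+Z_k,\qquad k=1,\dots,K, \label{channel}
\end{align}
where $a$ is real and the noise is i.i.d. over time.

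\begin{definition}
A code of length $n$ and rates $(R_1,\dots,R_K)$ has $K$ independent uniform messages, the $k$th taking $\lceil e^{nR_k}\rceil$ values. Encoder $k$ maps its message to a codeword with $\E\|X_k^n\|^2\leq nP$, and decoder $k$ estimates this message from $Y_k^n$. The rates are \emph{achievable} if the average error probability can be made to vanish as $n\to\infty$. The \emph{sum capacity per user} $C$ is the supremum of $\frac1K\sum_kR_k$ over achievable rates.
\end{definition}

By symmetry and time sharing, $C$ is also the largest rate that all users can achieve simultaneously. Our bounds are expressed through the quadratic form
\begin{align}
Q(v)=v_1^2+\frac{v_2^2}{m}+P(v_1+av_2)^2,\qquad \det Q=a^2P+\frac{1+P}{m}, \label{Q}
\end{align}
and the quantities
\begin{align*}
C^*=\tfrac14\log\det Q,\qquad \bar C=\min\{\mathcal{C}(P),\,C^*\}.
\end{align*}
We let $\mathcal{V}$ be the set of $v\in\mathbb{Z}^2$ with $\gcd(v_1,v_2)=1$ and $v_1\neq0$.

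\section{Achievable Rate for a General Symmetric GIC}
In this section, we derive an inner bound that holds for every $a$ and $P$.

\begin{theorem}
\label{inner}
For every $f\geq0$,
\begin{align}
C\geq\min\Big\{C^*-\frac f4\log m,\ \ \min_{v\in\mathcal{V}}\Big[\frac12\log Q(v)+f\log|v_1|\Big]\Big\}. \label{innerbound}
\end{align}
\end{theorem}

\begin{remark}
Each user draws $(1+f)n$ integers from a coset of a common linear code and transmits only the first $n$. A decoding error changes the pair (own codeword, sum of the other codewords) by a matrix with two columns. The first term in \eqref{innerbound} accounts for errors of rank two. The second accounts for errors of rank one, whose rows are multiples of $v$. When $v$ is long, such errors are easy to detect on the untransmitted coordinates.
\end{remark}

\begin{remark}
Decoding sums of codewords is the compute-and-forward strategy \cite{NG}. The case $f=0$ is essentially the joint decoding analysis of \cite{OE,Lim}, where errors are also classified by rank. Our proof uses common parity checks as in \cite{KM} and treats syndromes as shared randomness as in \cite{YAG}. The untransmitted coordinates are the new ingredient.
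\end{remark}

\subsection{Proof of Theorem \ref{inner}}
We first state the rate for an arbitrary integer input and then let the input approach a Gaussian.

\begin{lemma}
\label{coding}
Let $U$ be integer valued, with finite support, zero mean and variance $\sigma^2>0$. Let $V$ be a sum of $m$ further independent copies of $U$, and put $Y=\sqrt P(U+aV)/\sigma+Z$ and $T_v=v_2U-v_1V$. Then
\begin{align*}
C\geq(1+f)H(U)-\max\Big\{&\tfrac12\big[H(U,V|Y)+fH(U,V)\big],\\
&\sup_{v\in\mathcal{V}}\big[H(U,V|Y,T_v)+fH(U,V|T_v)\big]\Big\}.
\end{align*}
\end{lemma}

\begin{IEEEproof}
The proof is given in Appendix \ref{appcoding}.
\end{IEEEproof}

Let $U$ be a centered symmetric binomial variable with an even number of trials, so that $H(U)=\frac12\log(2\pi e\sigma^2)+o(1)$ as $\sigma\to\infty$. The best linear estimate of $(U,V)$ from $Y$ has error covariance $\sigma^2Q^{-1}$. Adding an independent vector uniform on the unit square and applying the Gaussian maximum entropy bound, we get
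\begin{align*}
H(U,V|Y)\leq\tfrac12\log\det\big(2\pi e(\sigma^2Q^{-1}+I/12)\big).
\end{align*}
Hence $H(U)-\frac12H(U,V|Y)\geq C^*-o(1)$.

For $v\in\mathcal{V}$, choose $c\in\mathbb{Z}^2$ with $c_1v_1+c_2v_2=1$. The integers $T_v$ and $c_1U+c_2V$ determine $(U,V)$. The best linear estimate of $c_1U+c_2V$ from $(Y,T_v)$ has mean squared error $\sigma^2/Q(v)$. Indeed, this error depends only on second moments, and in the Gaussian case fixing $T_v$ confines $(U,V)$ to a line with direction $v$. Therefore
\begin{align*}
H(U)-H(U,V|Y,T_v)\geq-\tfrac12\log\Big(\frac1{Q(v)}+\frac1{12\sigma^2}\Big)-o(1),
\end{align*}
uniformly in $v$. The same two estimates with $P=0$, for which $\det Q=1/m$ and $Q(v)\geq v_1^2$, give
\begin{align*}
H(U)-\tfrac12H(U,V)&\geq-\tfrac14\log m-o(1),\\
H(U)-H(U,V|T_v)&\geq-\tfrac12\log\Big(\frac1{v_1^2}+\frac1{12\sigma^2}\Big)-o(1).
\end{align*}
We substitute these into Lemma \ref{coding} and let $\sigma\to\infty$. Since $|v_1|\geq1$ and $Q(v)\to\infty$ as $\|v\|\to\infty$, only finitely many $v$ affect the limit, and \eqref{innerbound} follows.

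\section{Outer Bound under Strong Interference}
In this section, we show that no code can exceed the first term of \eqref{innerbound} evaluated at $f=0$.

\begin{theorem}
\label{outer}
If $a^2\geq40K$ and $P\geq1$, then $C\leq\bar C$.
\end{theorem}

\begin{remark}
The inequality $C\leq C^*$ can be written as $C+(C+\frac12\log m)\leq\mathcal{C}(P+ma^2P)$. The term in parentheses is the room taken by the interference. It takes the place of the value $\xi(b)=R_3$ that \cite{LE} obtains for a single strong interferer. The increment $\frac12\log m$ resembles Tao's discrete entropy power inequality \cite{Tao}, but here it is needed in every dimension of a long codeword.
\end{remark}

\subsection{Proof of Theorem \ref{outer}}
The proof has three steps. Lemma \ref{basic} bounds the entropy of the interference by means of fictitious Gaussian observations, which act as auxiliary receivers in the sense of \cite{GN}. Proposition \ref{sumentropy} combines two instances of this bound. Lemma \ref{substitution} relates the result to the actual channel output.

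We normalize the inputs to unit power. Let $X_1,\dots,X_m$ be independent random vectors in $\mathbb{R}^n$ with finite support, zero mean and $\E\|X_j\|^2=n$. They represent the interferers of one receiver. Let $X$ be the $m\times n$ matrix with these rows, and let $S=\sum_jX_j$.

\begin{definition}
For an $m\times m$ matrix $A\succeq I$, let $O_A=(A-I)^{1/2}X+Z$ and
\begin{align*}
\Phi(A)=\tfrac1nI(X;O_A),\qquad d(A)=\tfrac12\log\det A-\Phi(A).
\end{align*}
We call $d(A)$ the \emph{deficit} of $O_A$. For $s\geq1$, the deficit of a single input is $d_j(s)=\frac12\log s-\frac1nI(X_j;\sqrt{s-1}X_j+Z)$, and $\bar d(s)=\frac1m\sum_{j=1}^md_j(s)$.
\end{definition}

For $x\in\mathbb{R}^m$, write $u=\one^Tx$ and $x_\perp=x-\frac um\one$. For $s\geq1/m$ and $b\geq1$, let $J(s,b)$ be the form $su^2+b\|x_\perp\|^2$. Then $J(1/m,1)=I$ and $\det J(s,b)=msb^{m-1}$. Observing $O_{J(s,1)}$ is equivalent to observing $\sqrt{s-1/m}\,S+Z$. We set
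\begin{align*}
G(s,b)=d(J(s,b))-d(J(s,1)).
\end{align*}

\begin{lemma}
\label{calculus}
The following properties hold.
\begin{enumerate}
\item $\Phi$ and $d$ are nonnegative and nondecreasing with respect to $\preceq$. Also $d_j(s)\geq0$ and $d(sI)=m\bar d(s)$.
\item $\Phi$ is concave.
\item $G(s,b)$ is nonnegative, nondecreasing in $s$, and convex as a function of $\tau=1-1/b$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
The proof is given in Appendix \ref{appcalculus}.
\end{IEEEproof}

Put $s_*=a^2P+1/m$ and
\begin{align*}
\rho_j=\tfrac1nI(X_j;\sqrt PX_j+Z),\qquad \Lambda=\tfrac1nI(S;a\sqrt PS+Z)=\Phi(J(s_*,1)).
\end{align*}
Our aim is to bound from above the quantity
\begin{align*}
\Delta=\frac1m\sum_{j=1}^m\rho_j+\frac12\log m-\Lambda.
\end{align*}

\begin{lemma}
\label{basic}
Let $s,b>1$ satisfy $1/s+1/b\leq1$ and $P+s+b\leq a^2P$. Let $A_j$ be the form $su^2+b\|x-ue_j\|^2$. Then $A_j\succeq I$ and
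\begin{align}
\Delta\leq\frac1m\sum_{j=1}^md(A_j)-\bar d(s)-G(s_*,b). \label{basiceq}
\end{align}
\end{lemma}

\begin{IEEEproof}
By the triangle and Cauchy--Schwarz inequalities,
\begin{align*}
\|x\|^2\leq(|u|+\|x-ue_j\|)^2\leq(1/s+1/b)\,x^TA_jx,
\end{align*}
so $A_j\succeq I$. Let $w_j=e_j-\frac1m\one$. Then $x-ue_j=x_\perp-uw_j$, $\sum_jw_j=0$ and $\|w_j\|^2=1-1/m$. The form $A_j$ is $J(s,b)$ composed with the map $x\mapsto x-uw_j$, which has determinant one. It follows that
\begin{align}
e_j^TA_je_j=s,\qquad\det A_j=msb^{m-1},\qquad\frac1m\sum_jA_j=J\big(s+b(1-\tfrac1m),\,b\big). \label{algebra}
\end{align}

Let $T=\sqrt PS+Z'$, and let $X_{-j}$ denote the inputs other than $X_j$. The pair $(O_{A_j},T)$ is equivalent to $O_{A_j+P\one\one^T}$. Hence
\begin{align*}
n\rho_j=I(X_j;T|X_{-j})&\leq I(X_j;O_{A_j}|X_{-j})+I(X_j;T|O_{A_j},X_{-j})\\
&\leq I(X_j;O_{A_j}|X_{-j})+I(X;T|O_{A_j})\\
&=n\big[\tfrac12\log s-d_j(s)+\Phi(A_j+P\one\one^T)-\Phi(A_j)\big],
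\end{align*}
where the last step uses $e_j^TA_je_j=s$. By \eqref{algebra} and parts 1 and 2 of Lemma \ref{calculus},
\begin{align*}
\frac1m\sum_j\Phi(A_j+P\one\one^T)\leq\Phi(J(s_*,b))=\Lambda+\frac{m-1}2\log b-G(s_*,b).
\end{align*}
Averaging over $j$ and substituting $\Phi(A_j)=\frac12\log(msb^{m-1})-d(A_j)$ gives \eqref{basiceq}.
\end{IEEEproof}

The left side of \eqref{basiceq} does not depend on $(s,b)$. We can therefore use two choices, arranged so that the negative terms of each absorb positive terms of the other.

\begin{proposition}
\label{sumentropy}
If $a^2P\geq P+8m$, then
\begin{align}
\Big(1+\frac1{2m}\Big)\Delta\leq d(J(8m,1))-\frac12\bar d(4m). \label{sumeq}
\end{align}
\end{proposition}

\begin{IEEEproof}
First take $s=b=2$. We have $u^2\leq m\|x\|^2$ and $\|x-ue_j\|^2=\sum_{i\neq j}x_i^2+(\sum_{i\neq j}x_i)^2\leq m\|x\|^2$. Thus $A_j\preceq4mI$, and \eqref{basiceq} gives
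\begin{align}
\Delta\leq m\bar d(4m)-G(s_*,2). \label{coarse}
\end{align}

Next take $s=4m$ and $\frac1b=1-\frac1{4m}$, and define $b'$ by $\frac1{b'}=\frac1b-\frac{1-1/m}{4m}$. By Cauchy--Schwarz,
\begin{align*}
\|x_\perp-uw_j\|^2\leq\Big(\frac1{b'}+\frac{1-1/m}{4m}\Big)\big(b'\|x_\perp\|^2+4mu^2\big)=\frac1b\big(b'\|x_\perp\|^2+4mu^2\big).
\end{align*}
Hence $A_j\preceq J(8m,b')$. Since $s_*\geq8m$,
\begin{align*}
d(A_j)\leq d(J(8m,1))+G(8m,b')\leq d(J(8m,1))+G(s_*,b').
\end{align*}
Now $\frac1{b'}=(1-\kappa)\frac1b+\frac\kappa2$ with $\kappa=\frac{m-1}{m(2m-1)}\leq\frac1{2m}$. Part 3 of Lemma \ref{calculus} therefore gives $G(s_*,b')\leq G(s_*,b)+\frac1{2m}G(s_*,2)$, and \eqref{basiceq} becomes
\begin{align}
\Delta\leq d(J(8m,1))+\frac1{2m}G(s_*,2)-\bar d(4m). \label{fine}
\end{align}
Adding $\frac1{2m}$ times \eqref{coarse} to \eqref{fine} gives \eqref{sumeq}.
\end{IEEEproof}

The deficit $d(J(8m,1))$ refers to the interference observed in Gaussian noise, whereas the receiver observes it together with its own codeword. The next lemma exchanges the two. It plays the role of the half-bit step in \cite{LE}. The use of transportation inequalities for such exchanges is due to Polyanskiy and Wu \cite{PW}.

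\begin{lemma}
\label{substitution}
Let $a^2\geq40K$ and $P\geq4m$. Let $X_0$ be independent of $X$, with finite support, zero mean and $\E\|X_0\|^2=n$. Put $Y=\sqrt P(X_0+aS)+Z$ and $d_Y=\mathcal{C}(P+ma^2P)-\frac1nI(X_0,X;Y)$. Then $d_Y\geq0$ and
\begin{align*}
d(J(8m,1))\leq d_Y+\tfrac12d_0(4m).
\end{align*}
\end{lemma}

\begin{IEEEproof}
The proof is given in Appendix \ref{appsubstitution}.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{outer}]
Since $C\leq\mathcal{C}(P)$ always holds, we may assume $C^*<\mathcal{C}(P)$. Then $a^2P<(1+P)^2$, so $P>a^2-3\geq4m$, and both Proposition \ref{sumentropy} and Lemma \ref{substitution} apply.

Take any code, subtract the mean from each codeword and divide by $\sqrt P$. Append one channel use in which each user sends an independent random sign, scaled so that its total energy equals the new block length. These operations do not decrease $I(X_k;Y_k)$. By Fano's inequality, it therefore suffices to show that $\sum_kr_k\leq KC^*$ for independent normalized inputs $X_1,\dots,X_K$ of any length $n$, where $r_k=\frac1nI(X_k;Y_k)$.

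Let $\Lambda_k$, $\Delta_k$ and $d_{Y,k}$ be the quantities above for receiver $k$, whose interferers are the users $j\neq k$. Proposition \ref{sumentropy} and Lemma \ref{substitution} give
\begin{align*}
\Big(1+\frac1{2m}\Big)\Delta_k\leq d_{Y,k}+\frac12d_k(4m)-\frac1{2m}\sum_{j\neq k}d_j(4m).
\end{align*}
The individual deficits cancel when we sum over $k$. Since $d_{Y,k}\geq0$, we obtain
\begin{align}
\sum_k\Delta_k\leq\sum_kd_{Y,k}. \label{cancel}
\end{align}
By the chain rule, $r_k=\mathcal{C}(P+ma^2P)-d_{Y,k}-\Lambda_k$. Revealing the interferers to receiver $k$ shows that $r_k\leq\rho_k$. Consequently
\begin{align*}
2\sum_kr_k\leq\sum_k(r_k+\rho_k)=K\Big[\mathcal{C}(P+ma^2P)-\frac12\log m\Big]+\sum_k(\Delta_k-d_{Y,k})\leq2KC^*,
\end{align*}
where the last step uses \eqref{cancel}.
\end{IEEEproof}

\section{Sum Capacity under the Strong/Very Strong Interference Condition}
We now compare the two bounds. Define the complex number
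\begin{align*}
z=\frac{aP+\mathrm{i}\sqrt{\det Q}}{1+P},\qquad y=\operatorname{Im}z.
\end{align*}
Expanding \eqref{Q} shows that
\begin{align}
Q(v)=(1+P)\,|v_1+zv_2|^2,\qquad C^*=\mathcal{C}(P)+\tfrac12\log y. \label{modular}
\end{align}

\begin{definition}
For coprime integers $p$ and $q\geq1$, the \emph{Ford disc} $\mathcal{F}_{p/q}$ is the set of $z$ with $|qz-p|^2<\operatorname{Im}z$. It is the open disc of radius $1/(2q^2)$ in the upper half plane that touches the real axis at $p/q$. The \emph{depth} of a point $z\in\mathcal{F}_{p/q}$ is $\delta=\frac12\log(y/|qz-p|^2)$.
\end{definition}

\subsection{Exact Sum Capacity}

\begin{theorem}
\label{capacity}
Let $a^2\geq40K$ and $P\geq1$. If $z$ lies in no Ford disc, which includes the case $y\geq1$, then
\begin{align}
C=\min\Big\{\frac12\log(1+P),\ \frac14\log\Big(a^2P+\frac{1+P}{K-1}\Big)\Big\}. \label{exact}
\end{align}
If $z\in\mathcal{F}_{p/q}$ has depth $\delta$, then $|p|\geq q|a|/4$ and
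\begin{align}
0\leq C^*-C\leq\frac{\delta\log m}{\log m+4\log|p|}. \label{gap}
\end{align}
\end{theorem}

\begin{IEEEproof}
The upper bounds on $C$ are Theorem \ref{outer}. If $z$ lies in no Ford disc, then by \eqref{modular} every $v\in\mathcal{V}$ with $v_2\neq0$ has $\frac12\log Q(v)\geq C^*$, while $\frac12\log Q(\pm1,0)=\mathcal{C}(P)$. Theorem \ref{inner} with $f=0$ gives \eqref{exact}.

Now let $z\in\mathcal{F}_{p/q}$. Then $|p|/q\geq|\operatorname{Re}z|-\frac12\geq|a|/4$ and $\frac12\log Q(-p,q)=C^*-\delta$. For linearly independent $v,w\in\mathbb{Z}^2$, Hadamard's inequality gives
\begin{align}
Q(v)Q(w)\geq(v_1w_2-v_2w_1)^2\det Q\geq\det Q. \label{hadamard}
\end{align}
Hence every $v\in\mathcal{V}$ other than $\pm(-p,q)$ has $\frac12\log Q(v)\geq C^*$. Theorem \ref{inner} with $f=4\delta/(\log m+4\log|p|)$ gives \eqref{gap}.
\end{IEEEproof}

\begin{remark}
The Ford discs leave gaps at arbitrarily small heights. On a horizontal line of height $y\to0$, the uncovered proportion tends to $1-3/\pi\approx4.5\%$ \cite{ACZ}. Thus the exact result is not confined to the neighborhood of very strong interference.
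\end{remark}

\begin{corollary}
\label{verystrong}
Let $P\geq40K$ and $a\neq0$. All users can simultaneously achieve $\mathcal{C}(P)$ if and only if
\begin{align}
a^2\geq\frac{1+P}{P}\Big(1+P-\frac1{K-1}\Big). \label{threshold}
\end{align}
\end{corollary}

\begin{IEEEproof}
Condition \eqref{threshold} is equivalent to $y\geq1$, and it implies $a^2\geq40K$. For $a^2\geq40K$, the claim follows from Theorems \ref{outer} and \ref{capacity}. For $0<a^2<40K$, reveal all messages but two to the receivers. The remaining pair has sum rate at most $\mathcal{C}(P+a^2P)$ if $a^2\geq1$ \cite{Sato}, and at most $\mathcal{C}(P)+\mathcal{C}(\frac P{1+a^2P})$ if $a^2<1$ \cite{Sason}. Both are less than $2\mathcal{C}(P)$ because $0<a^2<1+P$.
\end{IEEEproof}

\begin{remark}
The threshold \eqref{threshold} lies strictly between the two-user threshold $1+P$ \cite{Carleial} and the sufficient condition $(1+P)^2/P$ of \cite{Sridharan}. Its sufficiency can also be deduced from \cite{NG}. The new statement is its necessity.
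\end{remark}

\subsection{Sum Capacity to Within a Vanishing Gap}
Inside the Ford discs, the gap \eqref{gap} is usually small because $\log|p|$ is much larger than $\delta$.

\begin{corollary}
\label{almostall}
Let $a^2\geq40K$, and suppose that for every $\epsilon>0$ there is a $c>0$ such that $|qa-p|\geq cq^{-1-\epsilon}$ for all integers $p$ and $q\geq1$. Then
\begin{align*}
C=\frac14\log P+\frac14\log\Big(a^2+\frac1{K-1}\Big)+o(1)\qquad\text{as }P\to\infty.
\end{align*}
The approximation hypothesis holds for almost every $a$ and, by Roth's theorem \cite{Roth}, for every algebraic irrational $a$.
\end{corollary}

\begin{IEEEproof}
By Theorem \ref{capacity}, we need only consider those $P$ for which $z$ lies in some $\mathcal{F}_{p/q}$. Since $|p|\geq q$,
\begin{align*}
q^2+c^2Pq^{-2-2\epsilon}\leq Q(-p,q)<\sqrt{\det Q}=O(\sqrt P).
\end{align*}
This gives $\log q\geq\frac{\log P}{4+4\epsilon}-O(1)$. The left side is also at least a constant times $P^{1/(2+\epsilon)}$, so $\delta\leq\frac\epsilon8\log P+O(1)$. By \eqref{gap}, $\limsup_{P\to\infty}(C^*-C)\leq\frac{\epsilon(1+\epsilon)}8\log m$, and $\epsilon$ is arbitrary.
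\end{IEEEproof}

The next statement is nonasymptotic. It shows that any prescribed gap holds outside a set of gains that shrinks polynomially in the interference power.

\begin{corollary}
Let $g\geq\sqrt{40K}$, $P\geq1$ and $f>0$. The fraction of gains $a\in[g,2g]$ for which $\bar C-C>\frac f4\log m$ is at most $72\,(g^2P)^{-f/(4+4f)}$.
\end{corollary}

\begin{IEEEproof}
Put $B=3g\sqrt P\geq\sqrt{\det Q}$. For such a gain, Theorem \ref{capacity} shows that $y<1$. Theorem \ref{inner} then provides $p/q$ with $z\in\mathcal{F}_{p/q}$ and $Q(-p,q)\,|p|^{2f}<B$. Here $qg/4\leq p\leq3qg$. Since $Q(-p,q)\geq p^2+P(qa-p)^2$, we get
\begin{align*}
q<\frac4gB^{1/(2+2f)},\qquad\Big|a-\frac pq\Big|<\frac1q\sqrt{\frac BP}.
\end{align*}
For each $q$, the at most $3qg$ resulting intervals have total length at most $6g\sqrt{B/P}$. Summing over $q$ and dividing by $g$ gives at most $72B^{-f/(2+2f)}$.
\end{IEEEproof}

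\subsection{GIC with Alternating Direct Links}
The Ford discs arise because the ratio of the cross gain to the direct gain is the same in every channel use. Consider instead
\begin{align}
Y_k(t)=(-1)^tX_k(t)+a\sum_{j\neq k}X_j(t)+Z_k(t), \label{alternating}
\end{align}
which is equivalent to two parallel symmetric GICs with cross gains $a$ and $-a$.

\begin{theorem}
For all $a^2\geq40K$ and $P\geq1$, the sum capacity per user of \eqref{alternating} is given by \eqref{exact}.
\end{theorem}

\begin{IEEEproof}
For the converse, apply Lemma \ref{substitution} with $X_0(t)=(-1)^tX_k(t)$. Sign changes preserve $\rho_k$ and $d_k(4m)$, so the proof of Theorem \ref{outer} is otherwise unchanged.

For achievability, repeat the proof of Theorem \ref{inner} with $f=0$. Each conditional entropy is now an average over the two signs, and the negative sign replaces $Q(v)$ by $Q(v_1,-v_2)$, which has the same determinant. The resulting rate is
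\begin{align*}
\min\Big\{C^*,\ \min_{v\in\mathcal{V}}\tfrac14\log\big[Q(v_1,v_2)\,Q(v_1,-v_2)\big]\Big\}.
\end{align*}
The term for $v$ equals $\mathcal{C}(P)$ if $v_2=0$. Otherwise it is at least $C^*$ by \eqref{hadamard}.
\end{IEEEproof}

\begin{remark}
Some condition stronger than $a^2\geq1$ is necessary here. If each user repeats every symbol twice and each receiver subtracts its two outputs, as in \cite{CJ}, the rate is $\frac14\log(1+2P)$. This exceeds $C^*$ when $a^2<2-1/m$.
\end{remark}

\subsection{Numerical Results}
Let $K=3$ and $P=200$, with rates in bits. Corollary \ref{verystrong} places the very strong interference threshold at $a^2=201.5025$.

For $a=12.5$ we have $z\approx12.438+0.881\mathrm{i}$, which is at positive distance from the union of the Ford discs. Hence \eqref{exact} holds for all $(a,P)$ near this point. At the point itself, $C=\frac14\log_231350.5\approx3.734$, while the interference-free capacity is about $3.826$.

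For $a=12$, the point $z$ lies in $\mathcal{F}_{12/1}$ at a depth of about $0.117$ bits. Theorem \ref{inner} with $f=0$ gives only $3.587$. With untransmitted coordinates, \eqref{gap} gives $3.697\leq C\leq3.705$.

\section{Conclusion}
We have derived inner and outer bounds for the symmetric $K$-user GIC with strong interference. For $a^2\geq40K$ and $P\geq1$, they determine the sum capacity exactly outside the Ford discs. They also determine it up to a vanishing term at high power for almost every such gain, and they locate the very strong interference threshold for $P\geq40K$. With alternating direct links, no gains in the range $a^2\geq40K$ need to be excluded. For the constant channel, we have not determined the exact sum capacity inside the Ford discs, and we have no matching converse for $a^2<40K$.

\appendices
\section{Proof of Lemma \ref{coding}}
\label{appcoding}
\begin{IEEEproof}
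Fix $\epsilon>0$ and put $N=n+\lfloor fn\rfloor$. Let $M\geq1$ bound the difference between any two values of $U$ and between any two values of $V$, and fix a prime $\ell>2M^2$. Let $\mathcal{V}_M$ be the finite set of $v\in\mathcal{V}$ with $|v_1|,|v_2|\leq M$.

\textit{Input distribution}:

User $k$ draws a vector $\mathbf{U}_k$ of $N$ i.i.d. copies of $U$. Its input $\mathbf{X}_k$ consists of the first $n$ entries multiplied by $\sqrt P/\sigma$. Let $\mathsf{H}$ be an independent uniformly random $L\times N$ matrix over $\mathbb{F}_\ell$, and let $\Theta=(\mathsf{H},\mathsf{H}\mathbf{U}_1,\dots,\mathsf{H}\mathbf{U}_K)$. The inputs are conditionally independent given $\Theta$ and have average power $P$. We regard $n$ channel uses as one letter, use $\Theta$ for coded time sharing, and treat interference as noise \cite[Ch.~6]{EGK}. This achieves the rates $\frac1nI(\mathbf{X}_k;\mathbf{Y}_k|\Theta)$, and
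\begin{align}
I(\mathbf{X}_k;\mathbf{Y}_k|\Theta)=I(\mathbf{U}_k;\mathbf{Y}_k|\Theta)\geq NH(U)-L\log\ell-H(\mathbf{U}_k|\mathbf{Y}_k,\Theta). \label{tin}
\end{align}
It remains to choose $L$ so that the last term is $o(n)$.

\textit{Estimation of $\mathbf{U}_k$}:

Write $\mathbf{U}=\mathbf{U}_k$, $\mathbf{V}=\sum_{j\neq k}\mathbf{U}_j$ and $\mathbf{Y}=\mathbf{Y}_k$. Let
\begin{align*}
h_0&=nH(U,V|Y)+(N-n)H(U,V),\\
h_v&=nH(U,V|Y,T_v)+(N-n)H(U,V|T_v).
\end{align*}
Given $\mathbf{Y}$, list the pairs $(\mathbf{u},\mathbf{w})$ whose conditional probabilities as values of $(\mathbf{U},\mathbf{V})$ satisfy
\begin{align*}
\Pr(\mathbf{u},\mathbf{w}\,|\,\mathbf{Y})\geq e^{-h_0-n\epsilon},\qquad\Pr(\mathbf{u},\mathbf{w}\,|\,\mathbf{Y},v_2\mathbf{u}-v_1\mathbf{w})\geq e^{-h_v-n\epsilon}\quad\text{for all }v\in\mathcal{V}_M.
\end{align*}
By the law of large numbers, the true pair is listed with probability tending to one. The syndromes $\mathsf{H}\mathbf{U}$ and $\mathsf{H}\mathbf{V}$ are functions of $\Theta$. The estimator outputs the first component of any listed pair with these syndromes.

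\textit{Error analysis}:

The list and the true pair are independent of $\mathsf{H}$. For a listed pair with $\mathbf{u}\neq\mathbf{U}$, let $\mathsf{E}$ be the $N\times2$ matrix with columns $\mathbf{u}-\mathbf{U}$ and $\mathbf{w}-\mathbf{V}$. Its minors have absolute value at most $2M^2<\ell$, so it has the same rank over $\mathbb{F}_\ell$ as over $\mathbb{Q}$.

If the rank is two, then $\Pr(\mathsf{H}\mathsf{E}=0)=\ell^{-2L}$, and the list has at most $e^{h_0+n\epsilon}$ entries. If the rank is one, then $\Pr(\mathsf{H}\mathsf{E}=0)=\ell^{-L}$. In this case all rows of $\mathsf{E}$ are multiples of some $v\in\mathcal{V}_M$, so $v_2\mathbf{u}-v_1\mathbf{w}=v_2\mathbf{U}-v_1\mathbf{V}$. For each $v$, at most $e^{h_v+n\epsilon}$ listed pairs satisfy this equation.

By the union bound, the error probability vanishes if $L$ is the least integer with
\begin{align*}
L\log\ell\geq\max\Big\{\tfrac12h_0,\ \max_{v\in\mathcal{V}_M}h_v\Big\}+2n\epsilon.
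\end{align*}
Fano's inequality then gives $H(\mathbf{U}_k|\mathbf{Y}_k,\Theta)=o(n)$. We substitute into \eqref{tin}, and let $n\to\infty$ and then $\epsilon\to0$.
\end{IEEEproof}

\section{Proof of Lemma \ref{calculus}}
\label{appcalculus}
\begin{IEEEproof}
\textit{Part 1}: Since $\E[XX^T]=nI$, we have $\E[O_AO_A^T]=nA$. Therefore $nd(A)$ is the relative entropy between the law of $O_A$ and the law it would have if $X$ were standard Gaussian. In particular $d(A)\geq0$, and likewise $d_j(s)\geq0$. If $I\preceq A'\preceq A$, then $(A'-I)^{1/2}=F(A-I)^{1/2}$ for some $F$ with $FF^T\preceq I$. Thus $O_{A'}$ can be generated as $FO_A+(I-FF^T)^{1/2}Z'$, whatever the law of $X$. Data processing gives the monotonicity of both $\Phi$ and $d$. The formula for $d(sI)$ follows from independence.

\textit{Part 2}: We use the known derivatives of mutual information with respect to a matrix signal-to-noise ratio \cite{RPD}; see also \cite{PP}. Let $W$ be a bounded random vector, let $\Gamma\succ0$, and let $\Sigma$ be the conditional covariance of $W$ given $\Gamma^{1/2}W+Z$. The first and second derivatives of $I(W;\Gamma^{1/2}W+Z)$ in a symmetric direction $\Omega$ are
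\begin{align}
\tfrac12\E\operatorname{tr}(\Omega\Sigma)\qquad\text{and}\qquad-\tfrac12\E\operatorname{tr}(\Omega\Sigma\Omega\Sigma). \label{derivatives}
\end{align}
The second is nonpositive, because $\operatorname{tr}(\Omega\Sigma\Omega\Sigma)$ is the squared Frobenius norm of $\Sigma^{1/2}\Omega\Sigma^{1/2}$. Taking $W$ to be the vectorization of $X$ and $\Gamma=I_n\otimes(A-I)$ proves concavity for $A\succ I$. It extends to $A\succeq I$ by continuity.

\textit{Part 3}: Nonnegativity follows from part 1. Let $X_\perp\in\mathbb{R}^{(m-1)n}$ collect the coordinates of the columns of $X$ in an orthonormal basis of $\one^\perp$. The observation $O_{J(s,b)}$ is equivalent to the pair $O'=\sqrt{s-1/m}\,S+Z'$ and $O''=\sqrt{b-1}X_\perp+Z''$. Hence
\begin{align*}
G(s,b)=\frac{m-1}2\log b-\frac1n\big[h(O''|O')-h(Z'')\big].
\end{align*}
Lowering $s$ degrades $O'$, so $G$ is nondecreasing in $s$.

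Fix $s$, and let $\eta(b)$ be $1/n$ times the minimum mean squared error of $X_\perp$ given $(O',O'')$. Applying \eqref{derivatives} conditionally on $O'$, and then Cauchy--Schwarz, gives
\begin{align*}
\frac{\partial G}{\partial b}=\frac12\Big(\frac{m-1}b-\eta\Big),\qquad\eta'=-\frac1n\E\operatorname{tr}\Sigma^2\leq-\frac{\eta^2}{m-1}.
\end{align*}
Since $db/d\tau=b^2$, we have $\partial G/\partial\tau=\frac12((m-1)b-b^2\eta)$. The derivative of this expression in $b$ is
\begin{align*}
\frac12\big(m-1-2b\eta-b^2\eta'\big)\geq\frac{(m-1-b\eta)^2}{2(m-1)}\geq0.
\end{align*}
Thus $G$ is convex in $\tau$. This computation is a variant of the one behind Costa's entropy power inequality \cite{Costa}.
\end{IEEEproof}

\section{Proof of Lemma \ref{substitution}}
\label{appsubstitution}
We use two known inequalities. Let $\gamma=\mathcal{N}(0,\lambda I_n)$, and let $\mu$ and $\nu$ have finite second moments. Talagrand's inequality \cite{Talagrand} states that
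\begin{align}
W_2^2(\mu,\gamma)\leq2\lambda D(\mu\|\gamma). \label{talagrand}
\end{align}
Next, let $\nu_t$ be the law of $e^{-t/\lambda}W+\sqrt{\lambda(1-e^{-2t/\lambda})}\,Z$, where $W\sim\nu$. This is the Wasserstein gradient flow of the displacement convex functional $D(\cdot\|\gamma)$. It satisfies the evolution variational inequality $\frac12\frac d{dt}W_2^2(\nu_t,\mu)\leq D(\mu\|\gamma)-D(\nu_t\|\gamma)$ for almost every $t$ \cite[Ch.~11]{AGS}. Since $D(\nu_t\|\gamma)$ is nonincreasing, integration gives
\begin{align}
D(\nu_t\|\gamma)\leq D(\mu\|\gamma)+\frac{W_2^2(\nu,\mu)}{2t}. \label{evi}
\end{align}

\begin{IEEEproof}[Proof of Lemma \ref{substitution}]
The quantity $nd_Y$ is the relative entropy between the law of $Y$ and $\mathcal{N}(0,(1+P+ma^2P)I_n)$, so it is nonnegative. Put
\begin{align*}
\beta=\frac{4m}{4m-1},\qquad\lambda=ma^2+\beta,\qquad N_0=X_0+\frac{Z'}{\sqrt{4m-1}}.
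\end{align*}
Let $\mu$ be the law of $aS+N_0$, and let $\nu$ be the law of $aS+\sqrt\beta Z''$.

The relative entropy between $N_0$ and $\sqrt\beta Z''$ is $nd_0(4m)$. We apply \eqref{talagrand} with variance $\beta$ and add the same independent vector $aS$ to both members of an optimal coupling. This gives
\begin{align}
W_2^2(\nu,\mu)\leq2\beta nd_0(4m). \label{wbound}
\end{align}
Since $P\geq4m$, the law $\mu$ is obtained by adding independent Gaussian noise to $Y/\sqrt P$. By data processing,
\begin{align}
D(\mu\|\gamma)\leq nd_Y. \label{mubound}
\end{align}

Let $r=4K/m$ and choose $2t=\lambda\log(1+r/\lambda)$. Up to scaling, $\nu_t$ is the law of $aS+\sqrt{\beta+r}\,Z$. Since $\beta\leq K/m$ and $a^2\geq40K$, we have $a^2/(\beta+r)\geq8m$. By part 1 of Lemma \ref{calculus},
\begin{align}
nd(J(8m,1))\leq nd\Big(J\Big(\frac{a^2}{\beta+r}+\frac1m,1\Big)\Big)=D(\nu_t\|\gamma). \label{nubound}
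\end{align}
Finally, $\log(1+x)\geq x/(1+x)$, $\lambda\geq8K$ and $K\leq2m$ give
\begin{align}
\frac1{2t}\leq\frac1r+\frac1\lambda\leq\frac14\Big(\frac mK+\frac1{2K}\Big)=\frac14\Big(1-\frac1{2K}\Big)\leq\frac1{4\beta}. \label{tbound}
\end{align}
Substituting \eqref{wbound}--\eqref{tbound} into \eqref{evi} completes the proof.
\end{IEEEproof}

\end{document}
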